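\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bbB}{{\mathbb B}}
\newcommand{\bbI}{{\mathbb I}}
\newcommand{\bbM}{{\mathbb M}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbW}{{\mathbb W}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vs}{\varsigma}
\newcommand{\vt}{\vartheta}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\Gam}{\Gamma}
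\newcommand{\gam}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}
\title[Optimal rates for signatures]{Optimal rates in strong invariance principles for signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal rate in the strong moment invariance principle for normalized iterated sums and integrals $\bbS_N^{(\nu)}$ of a weakly dependent stationary vector process with $q>2$ moments. One Brownian motion is constructed whose Lyons extension $\bbW_N^{(\nu)}$ satisfies, for all $\nu\geq 1$ and $p>2$, the bound $O(N^{-\delta})$ with $\delta=\min(\nu(\frac12-\frac1p),\frac12-\frac1q)$ for the $L^{q/\nu}$-norm of the $p/\nu$-variation of $\bbS_N^{(\nu)}-\bbW_N^{(\nu)}$. A logarithmic factor appears for one value of $p$ on each level $\nu\geq 2$. Neither term in the minimum can be increased. The dependence conditions are weaker than the mixing conditions under which Kifer obtained such a bound with a small $\delta>0$. The main tool is a coupling of Koml\'os--Major--Tusn\'ady type for a vector martingale together with its L\'evy area.
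\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Consider a centered stationary sequence $\xi(k)$ of random vectors in $\bbR^d$. Its signature is the collection of iterated sums
\begin{equation}\label{sums}
\Sig^{(\nu)}(s,t)=\sum_{[s]\leq k_1<\dots<k_\nu<[t]}\xi(k_1)\otimes\cdots\otimes\xi(k_\nu),\qquad\nu\geq 1.
\end{equation}
For a continuous time process $\xi(t)$ one takes instead
\begin{equation}\label{ints}
\Sig^{(\nu)}(s,t)=\int_{s\leq v_1\leq\dots\leq v_\nu\leq t}\xi(v_1)\otimes\cdots\otimes\xi(v_\nu)\,dv_1\cdots dv_\nu .
\end{equation}
When $\xi$ is weakly dependent, $\bbS_N^{(\nu)}(s,t)=N^{-\nu/2}\Sig^{(\nu)}(Ns,Nt)$ can be approximated by processes $\bbW_N^{(\nu)}$ built from a Brownian motion. Almost sure results of this kind are due to Friz and Kifer \cite{FK} and Kifer \cite{Ki25}. In \cite{Ki} Kifer proved, under general mixing conditions and with at least $8M$ moments, that for $2<p<3$ and $M>p/(p-2)$,
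\begin{equation}\label{kifer}
E\|\bbS_N^{(\nu)}-\bbW_N^{(\nu)}\|^{4M/\nu}_{p/\nu,[0,T]}=O(N^{-\ve_\nu}),\qquad\nu=1,\dots,4M.
\end{equation}
Here $\|\cdot\|_{p/\nu,[0,T]}$ is the $p/\nu$-variation and the $\ve_\nu$ are some positive numbers. The proof gives $\ve_1<1/(320d)$, and the exponents deteriorate as $\nu$ grows.

In this paper we determine the best exponent. If $\xi$ has $q>2$ moments and satisfies a projective condition, which follows from the assumptions of \cite{Ki} with $q=8M$, then
\begin{equation}\label{main}
\Big(E\|\bbS_N^{(\nu)}-\bbW_N^{(\nu)}\|^{q/\nu}_{p/\nu,[0,T]}\Big)^{\nu/q}\leq CN^{-\min\left(\nu(\frac12-\frac1p),\ \frac12-\frac1q\right)}
\end{equation}
for all $\nu\geq1$ and $2<p\leq\infty$. A power of $\log N$ has to be added in our bound when $\nu\geq2$ and the two terms in the minimum coincide. The first term cannot be improved for any sequence with a nonzero limiting covariance, and the second one cannot be improved even for independent variables. In particular, (\ref{kifer}) holds with $\ve_1=\ve_2=2M(p-2)/p$, and these values are exact.

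For $\nu=1$ and $p=\infty$ the bound (\ref{main}) is the rate of Koml\'os, Major and Tusn\'ady \cite{KMT}, known for independent vectors from \cite{Ei} and \cite{GZ}. For functions of independent innovations this rate was reached by Berkes, Liu and Wu \cite{BLW} when $d=1$. Very recently Li and Wu \cite{LW} obtained it in every dimension, under a condition with the sharp exponent on the physical dependence measure, and they treat suspension flows as well. Their assumptions and ours are of different kinds, since we use no representation through independent variables. For vector martingales the rate was known up to logarithms when $q\leq3$ (see \cite{CDM}, and \cite{Pa} for dynamical applications), while the spectral method of \cite{Gou} stops at $N^{-1/4+\ve}$. All these results concern ordinary sums in the supremum norm, and we know of no earlier optimal rate for iterated sums. A good coupling of the sums does not by itself give one. Comparing Riemann sums on a grid turns even a bounded error in $\Sig^{(1)}$ into an error $N^{3/4}$ in $\Sig^{(2)}(0,N)$, whereas (\ref{main}) requires $N^{1/2+1/q}$.

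We therefore couple the sums and their L\'evy area simultaneously. Starting from a Brownian motion, we insert the steps of an approximating martingale one after another, as in Lindeberg's method, and let the Brownian future absorb each replacement. Since two moments match, the future has to be moved only by about $1/L$ at the distance $L$ from the step (when $q\geq3$). Each move is local in time and preserves both the increment and the area over its time window. The errors can then be added up in absolute value.

Several ingredients are borrowed. The martingale approximation is Gordin's \cite{Gor}, and a second such approximation for the squares is used in \cite{KKM}. Zhai \cite{Zh} applied Lindeberg's method to the Wasserstein distance for a single sum. The transport along a linear interpolation of densities is the one used in \cite{Pe} and \cite{Le}. Correcting L\'evy areas by nonadapted shifts of Gaussian coordinates is a device from \cite{BGM} and \cite{ABBF}. The recursion in \cite{LW} also moves errors into later Gaussian increments, though by a different mechanism.

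Section \ref{sec2} contains the assumptions and the statements. In Section \ref{sec3} we collect auxiliary estimates and prove the strong approximation theorem for martingales. Sections \ref{sec4} and \ref{sec5} deal with the first two levels in discrete and continuous time, respectively. In Section \ref{sec6} we pass to all levels and to variational norms, and we prove the lower bounds.

\section{Preliminaries and main results}\label{sec2}
\subsection{Discrete time case}\label{subsec2.1}

We write $|\cdot|$ for Euclidean norms of tensors and $\|\zeta\|_r=(E|\zeta|^r)^{1/r}$ for any $r>0$. Fix $q>2$, a filtration $\cF_k$, $k\geq0$, and a nonincreasing sequence $\vr(l)$ with
\[
\sum_{l\geq1}l\vr(l)<\infty .
\]
Set $E_k=E(\cdot|\cF_k)$. A sequence $\zeta(k)$, $k\geq 0$, will be called an \emph{$L^r$-mixingale} if
\begin{equation}\label{A1}
\|E_k\zeta(k+l)\|_r+\|\zeta(k)-E_{k+l}\zeta(k)\|_r\leq\vr(l)\quad\mbox{for all }k,l\geq0.
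\end{equation}
Such a sequence is centered and bounded in $L^r$, but it need not be adapted. We say that a stationary sequence $\xi$ satisfies \emph{condition} (A$_q$) if it is an $L^q$-mixingale and
\begin{equation}\label{A2}
\|E_k(\xi(i)\otimes\xi(j))-E(\xi(i)\otimes\xi(j))\|_{q/2}\leq\vr(l)\quad\mbox{whenever }i,j\geq k+l .
\end{equation}

Let us compare this with the setup of \cite{Ki}. There one has $\sig$-algebras $\cF_{mn}$ increasing with the interval $[m,n]$, and the coefficients
\begin{gather*}
\varpi_{b,a}(l)=\sup_{k\geq0}\sup\{\|E(g|\cF_{-\infty,k})-Eg\|_a:\ g\mbox{ is }\cF_{k+l,\infty}\mbox{-measurable},\ \|g\|_b\leq1\},\\
\beta(a,l)=\sup_{k\geq0}\|\xi(k)-E(\xi(k)|\cF_{k-l,k+l})\|_a .
\end{gather*}
Suppose that $E\xi(0)=0$ and that for some $K\geq q$,
\begin{equation}\label{mix}
\|\xi(0)\|_K<\infty,\qquad\sum_{l\geq1}l\Big(\sup_{m\geq l}\beta(K,m)+\varpi_{K,q}(l)+\varpi_{K/2,q/2}(l)\Big)<\infty .
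\end{equation}
Take $\cF_k=\cF_{-\infty,k}$, and replace each $\xi(i)$ in (\ref{A1}) and (\ref{A2}) by $E(\xi(i)|\cF_{i-h,i+h})$ with $h=[l/2]$. This shows that (A$_q$) holds, with $\vr(l)$ a constant multiple of the bracket in (\ref{mix}) evaluated at $h$. Condition (2.4) of \cite{Ki} asks for $\|\xi(0)\|_K<\infty$ and
\[
\sum_{l\geq1} l\Big(\sqrt{\sup_{m\geq l}\beta(K,m)}+\varpi_{L,8M}(l)\Big)<\infty,\qquad K=\max(2L,8M).
\]
As $\varpi_{b,a}$ decreases in $b$ and increases in $a$, it implies (\ref{mix}), and so (A$_q$), with $q=8M$.

Under (A$_q$) the matrices
\begin{equation}\label{matr}
\Gam=\sum_{l\geq1}E(\xi(0)\otimes\xi(l)),\qquad\vs=E(\xi(0)\otimes\xi(0))+\Gam+\Gam^*
\end{equation}
are well defined (see Section \ref{sec4}). Given a Brownian motion $\cW$ with the covariance matrix $\vs$, set $\bbW^{(-1)}=0$, $\bbW^{(0)}=1$ and, with It\^o integrals,
\[
\bbW^{(\nu)}(s,t)=\int_s^t\bbW^{(\nu-1)}(s,v)\otimes d\cW(v)+\int_s^t\bbW^{(\nu-2)}(s,v)\otimes\Gam\,dv .
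\]
The limiting processes of \cite{Ki} are $\bbW_N^{(\nu)}(s,t)=N^{-\nu/2}\bbW^{(\nu)}(Ns,Nt)$. Their distribution does not depend on $N$. For a function $X(s,t)$ and $r>0$ put
\[
\|X\|_{r,[U,V]}=\sup_{U=t_0<\dots<t_n=V}\Big(\sum_i|X(t_i,t_{i+1})|^r\Big)^{1/r},
\]
which for $r=\infty$ means $\sup_{U\leq s<t\leq V}|X(s,t)|$.

\begin{theorem}\label{thm1}
Let $\xi$ satisfy {\rm (A$_q$)} with $q>2$. Then an extension of the probability space carries a Brownian motion $\cW$ with the covariance matrix $\vs$ for which the following holds. For all $\nu\geq1$, $p\in(2,\infty]$ and $T>0$ there is $C$ such that (\ref{main}) is true for all $N\geq2$, except that for $\nu\geq2$ and $\nu(\frac12-\frac1p)=\frac12-\frac1q$ the right hand side is multiplied by $(\log N)^{\nu/p}$.
\end{theorem}

\begin{theorem}\label{thm2}
Fix $\nu\geq1$ and $T>0$. The following statements hold for arbitrary couplings of $\xi$ and $\cW$, which may depend on $N$.

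{\rm (i)} If $\xi$ satisfies {\rm (A$_q$)}, $\vs\ne0$ and $2<p<\infty$, then for some $c>0$,
\[
\lim_{N\to\infty}P\big\{\|\bbS_N^{(\nu)}-\bbW_N^{(\nu)}\|_{p/\nu,[0,T]}\geq cN^{-\nu(\frac12-\frac1p)}\big\}=1 .
\]

{\rm (ii)} For any $q>2$ and any positive sequence $\ve_N\to0$ there are independent identically distributed centered real variables $\xi(k)\in L^q$ such that
\[
\limsup_{N\to\infty}P\big\{\|\bbS_N^{(\nu)}-\bbW_N^{(\nu)}\|_{\infty,[0,T]}\geq\ve_NN^{-(\frac12-\frac1q)}\big\}>0 .
\]
\end{theorem}

Thus, if $\vs\neq0$ and $\nu(\frac12-\frac1p)<\frac12-\frac1q$, then the $L^{q/\nu}$ Wasserstein distance between $\bbS_N^{(\nu)}$ and $\bbW^{(\nu)}$, that is the infimum of the left hand side of (\ref{main}) over all couplings, has the exact order $N^{-\nu(1/2-1/p)}$. For $q\geq6$ this covers the two rough path levels $\nu=1,2$ in the whole range $2<p<3$. The Borel--Cantelli lemma along $N=2^n$ also gives, for every $\ve>0$,
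\[
\sup_{0\leq s\leq t\leq N}|\Sig^{(\nu)}(s,t)-\bbW^{(\nu)}(s,t)|=o\big(N^{\frac{\nu-1}2+\frac1q}(\log N)^{\frac\nu q+\ve}\big)\quad\mbox{a.s.}
\]
We do not know whether a correction is really needed in the exceptional case of Theorem \ref{thm1}, and we do not claim that the summability condition on $\vr$ is sharp.

\subsection{Straightforward continuous time setup}\label{subsec2.2}

Let $\xi(t)$ be a measurable stationary process and define $\Sig^{(\nu)}$ by (\ref{ints}). Set
\[
\eta(k)=\Sig^{(1)}(k,k+1),\qquad F(k)=\Sig^{(2)}(k,k+1).
\]
Now $\vs$ is the matrix (\ref{matr}) of the sequence $\eta$, and
\begin{equation}\label{Gam}
\Gam=\sum_{l\geq1}E(\eta(0)\otimes\eta(l))+EF(0).
\end{equation}

\begin{theorem}\label{thm3}
Suppose that $\int_0^1|\xi(t)|dt\in L^q$, that $\eta$ satisfies {\rm (A$_q$)}, and that $F(k)-EF(0)$ is an $L^{q/2}$-mixingale. Then the conclusion of Theorem \ref{thm1} holds.
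\end{theorem}

The assumptions follow from (\ref{mix}) for the continuous time coefficients $\varpi$ and $\beta$: one makes the replacement described after (\ref{mix}) under the integral signs. Hence they hold with $q=8M$ in the situation of Theorem 2.2 of \cite{Ki}.

\subsection{Continuous time suspension setup}\label{subsec2.3}

Let $\vt$ be a measure preserving transformation of the probability space. Let $\tau$ be a roof function bounded away from $0$ and $\infty$, and put $\tau(k)=\tau\circ\vt^k$ and $\bar\tau=E\tau$. Consider a measurable process with $\xi(t+\tau(\om),\om)=\xi(t,\vt\om)$ for $t\geq0$. Following \cite{Ki}, we define $\Sig^{(\nu)}(s,t)$ by (\ref{ints}) with the limits $s\bar\tau$ and $t\bar\tau$ in place of $s$ and $t$. Set
\[
T_k=\bar\tau^{-1}\sum_{0\leq j<k}\tau(j),\qquad\eta(k)=\Sig^{(1)}(T_k,T_{k+1}),\qquad F(k)=\Sig^{(2)}(T_k,T_{k+1}),
\]
and define $\vs$ and $\Gam$ from $\eta$ and $F$ as in Section \ref{subsec2.2}.

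\begin{theorem}\label{thm4}
Suppose that $\int_0^\tau|\xi(t)|dt\in L^q$, that $\eta$ satisfies {\rm (A$_q$)}, that $\tau(k)-\bar\tau$ is an $L^q$-mixingale, and that $F(k)-EF(0)$ is an $L^{q/2}$-mixingale. Then the conclusion of Theorem \ref{thm1} holds.
\end{theorem}

\begin{remark}
The assumptions on $\xi$, $\eta$ and $\tau$ follow from those of Theorem 2.3 in \cite{Ki}. No condition on $F$ is listed there, but the proof applies a weak dependence estimate to the sums of $F(k)$. Some condition is indispensable. For instance, let $\tau=1$ and $\eta=0$, and let each excursion be a planar loop whose area is a nonconstant $\vt$-invariant function. Then $\bbS_N^{(2)}$ has a random limit, while $\bbW_N^{(2)}$ is deterministic.
\end{remark}

\section{Auxiliary estimates}\label{sec3}

In Sections \ref{sec3}--\ref{sec5} the intervals $I=[s,t]$ on which we compare processes have integer endpoints $0\leq s<t$. The letters $m,L,R$ run over the \emph{dyadic} numbers $1,2,4,\dots$. Constants $C$ may change from line to line, but they never depend on times or scales.

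\subsection{General estimates}\label{subsec3.1}

Let $h(I)=h(s,t)$ be a random function of an interval, and set $h^*(I)=\max_{I'\subset I}|h(I')|$ and $I_{m,j}=[jm,(j+2)m]$. We write $h=O_r(m^\ka)$ if
\[
E\sum_{0\leq j<n}h^*(I_{m,j})^r\leq Cnm^{\ka r}\quad\mbox{for all }m\mbox{ and }n\geq1 .
\]
By the H\"older inequality, $O_r(m^\ka)O_{r'}(m^{\ka'})=O_{r''}(m^{\ka+\ka'})$ when $1/r''=1/r+1/r'$. We call $h$ \emph{small} if
\[
E\max_\cP\sum_{I\in\cP}|h(I)|^q\leq CN\quad\mbox{for all }N\geq1,
\]
where $\cP$ runs over families of nonoverlapping subintervals of $[0,N]$. If $h$ is small then so is $h^*$, and therefore $h=O_q(m^{1/q})$. If $E\sum_{k\leq N}|\zeta_k|^q\leq CN$ for all $N\geq1$, then $\max_{k\in I}|\zeta_k|$ is small.

Let $\bbT=\bbR^d\oplus(\bbR^d)^{\otimes2}$ be the group with the product
\[
(x,y)(x',y')=(x+x',\,y+y'+x\otimes x').
\]
The quantity $\|(x,y)\|=\max(|x|,\sqrt{2|y|})$ is subadditive and $\|g^{-1}\|\leq2\|g\|$. For $\bbT$-valued functions $X=(X^{(1)},X^{(2)})$ and $Y$ of an interval we write $X\approx Y$ if
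\[
X^{(1)}-Y^{(1)}\mbox{ is small}\quad\mbox{and}\quad X^{(2)}-Y^{(2)}=O_{q/2}(m^{\frac12+\frac1q}).
\]
This is an equivalence relation.

\begin{lemma}\label{trim}
If $X^{(1)}=O_q(m^{1/2})$ and $Y(I)=g(I)X(I)g'(I)$, where $h=\|g\|+\|g'\|$ is small, then $X\approx Y$.
\end{lemma}
\begin{proof}
The first levels differ by at most $h$, and the second ones by at most $h^2+h|X^{(1)}|$.
\end{proof}

\begin{lemma}\label{sumlem}
Let $r>1$ and $A(s,t)=\sum_{s\leq k<t}\zeta_k$. Then $A=O_r(m^{\max(1/2,1/r)})$ in each of the following cases:

{\rm (a)} the $\zeta_k$ are martingale differences and $E\sum_{k<N}|\zeta_k|^r\leq CN$;

{\rm (b)} $\zeta_k$, $E_sA(s,t)$ and $A(s,t)-E_tA(s,t)$ are bounded in $L^r$. This holds, in particular, for an $L^r$-mixingale.
\end{lemma}
\begin{proof}
In case (a) the Burkholder inequality gives
\[
EA^*(I)^r\leq C|I|^{\max(r/2-1,0)}\sum_{s\leq k<t}E|\zeta_k|^r,\qquad I=[s,t].
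\]
In case (b), for $s\leq k\leq t$ the sum $A(s,k)$ differs from the martingale $E_kA(s,t)$ by a variable bounded in $L^r$. The maximum over $k$ of these variables has $L^r$-norm at most $C|I|^{1/r}$. The differences of the martingale are bounded in $L^r$, so the previous estimate applies to it.
\end{proof}

For $r=q/2$ the exponent in Lemma \ref{sumlem} is less than $\frac12+\frac1q$. Hence such sums can be added to the second level without affecting the relation $\approx$.

For $x\in\bbR^d$ and an antisymmetric matrix $a$ set $\exp(x+a)=(x,\frac12x\otimes x+a)$. These elements form the free nilpotent group $G\subset\bbT$ of step two, with
\begin{equation}\label{law}
\exp(x+a)\exp(x'+a')=\exp\big((x+x')+(a+a'+\tfrac12x\wedge x')\big),
\end{equation}
where $x\wedge x'=x\otimes x'-x'\otimes x$. Note that $\|\exp(\theta(x+a))\|\leq\sqrt\theta\|\exp(x+a)\|$ for $0\leq\theta\leq1$. The \emph{lift} of a Brownian or piecewise linear path $x_t$ with $x_0=0$ is $z_t=\exp(x_t+\frac12\int_0^tx\wedge dx)$. For any path in $G$ we write $z_{st}=z_s^{-1}z_t=\exp(x_{st}+a_{st})$.

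We will work with martingales $M_k\in\bbR^d$ having differences $D_k=M_k-M_{k-1}$, $D_0=0$. We assume that there are adapted symmetric matrices $u_k$ and a constant matrix $\vs\geq0$ such that for all $k\geq0$ and $N\geq1$,
\begin{equation}\label{mart}
E_k(D_{k+1}\otimes D_{k+1}+u_{k+1})=u_k+\vs,\qquad E\sum_{k\leq N}V_k\leq CN,
\end{equation}
where $V_k=|D_k|^q+|u_k|^{q/2}$. Let $X$ be the lift of the piecewise linear interpolation of $M-M_0$, and let $Q(s,t)=\sum_{s<k\leq t}|D_k|^2$.

\begin{lemma}\label{bdg}
For bounded stopping times $\sig\leq\sig'$, with $\cP$ running over families of nonoverlapping subintervals of $[\sig,\sig']$,
\begin{align*}
E\max_\cP\sum_{[s,t]\in\cP}\|X_{st}\|^q&\leq CEQ(\sig,\sig')^{q/2}\\
&\leq CE\Big(\big((\sig'-\sig)\,{\rm tr}\,\vs\big)^{q/2}+\bbI_{\{\sig<\sig'\}}\sum_{k=\sig}^{\sig'}V_k\Big).
\end{align*}
In particular, $M_t-M_s=O_q(m^{1/2})$.
\end{lemma}
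\begin{proof}
The first inequality is the Burkholder--Davis--Gundy inequality for the homogeneous $q$-variation, $q>2$, of a lifted martingale, proved in \cite{CF}. For the second one put $A_k=\sum_{j\leq k}|D_j|^2\bbI_{\{\sig<j\leq\sig'\}}$. Taking the trace in (\ref{mart}) and summing, we get $E_k(A_\infty-A_{k-1})\leq E_k\Xi$, where
\[
\Xi=(\sig'-\sig)\,{\rm tr}\,\vs+C\bbI_{\{\sig<\sig'\}}\max_{\sig\leq j\leq\sig'}(|D_j|^2+|u_j|).
\]
By Garsia's lemma \cite{Ga}, this inequality for an adapted increasing sequence implies $\|A_\infty\|_{q/2}\leq\frac q2\|\Xi\|_{q/2}$.
\end{proof}

\subsection{Heat kernel estimates}\label{subsec3.2}

Let $p_t$ be the density on $G$ of the lift of a standard Brownian motion at the time $t$. Denote by $\partial_x,\partial_a$ the left invariant derivatives in the directions $x,a$, and by $\partial_1,\dots,\partial_d$ those along the coordinate vectors of $\bbR^d$. Then $p_t(y)=p_t(y^{-1})$ and $\partial_tp_t=\frac12\sum_i\partial_i^2p_t$. Let $|y|_G$ be the Carnot--Carath\'eodory distance from $y$ to the identity. We use two known bounds. For every $\ve>0$, every product $\partial$ (possibly empty) of left invariant and time derivatives, and $\frac12\leq t\leq1$,
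\begin{equation}\label{gauss}
|\partial p_t(y)|\leq C_{\ve,\partial}\,e^{-(1-\ve)|y|_G^2/2},\qquad p_1(y)\geq c_\ve e^{-(1+\ve)|y|_G^2/2},
\end{equation}
with $c_\ve>0$. The first one is Theorem IV.4.2 of \cite{VSC}. The second one is proved in \cite{Va}, and it also follows by scaling from the small time lower bound of \cite{Lea}.

For $g=\exp(x+a)$ and $\ell\geq0$ define the vector of moments
\[
\mu(g,\ell)=(x,\ a,\ x\otimes x-\ell\,\Id).
\]
For $L>\ell$ put $k_L^{g,\ell}(y)=p_{L-\ell}(g^{-1}y)/p_L(y)$.

\begin{lemma}\label{heat}
There are functions $P_L^{g,\ell}$ on $G$, depending linearly on $\mu(g,\ell)$, with the following property. Let $r<\infty$ and $\delta=(\ell+\|g\|^2)/L$. Then, in the norm of $L^r(p_L(y)dy)$, we have $\|P_L^{g,\ell}\|_r\leq C_r(\delta^{1/2}+\delta)$, and
\[
\|k_L^{g,\ell}-1-P_L^{g,\ell}\|_r\leq C_r\delta^{3/2}\quad\mbox{if }L\geq\max(2\ell,\|g\|^2).
\]
\end{lemma}
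\begin{proof}
By scaling we may take $L=1$. Set
\[
P_1^{g,\ell}(y)=\frac1{p_1(y)}\Big(\partial_x+\partial_a+\frac12\partial_x^2-\frac\ell2\sum_i\partial_i^2\Big)p_1(y^{-1}).
\]
The function $\phi(\theta)=p_{1-\theta\ell}(y^{-1}\exp(\theta(x+a)))$ satisfies $\phi(1)/\phi(0)=k_1^{g,\ell}(y)$. Its $j$-th derivative is obtained by applying $(\partial_x+\partial_a-\ell\partial_t)^j$ to $p$. We have $|x|\leq\delta^{1/2}$ and $|a|+\ell\leq\delta$. So Taylor's formula with the third order remainder and (\ref{gauss}) give, for every $\ve>0$,
\[
|k_1^{g,\ell}(y)-1-P_1^{g,\ell}(y)|\leq C_\ve\delta^{3/2}e^{\ve|y|_G^2}.
\]
Similarly $|P_1^{g,\ell}(y)|\leq C_\ve(\delta^{1/2}+\delta)e^{\ve|y|_G^2}$. For small $\ve$ the exponential factor belongs to $L^r(p_1dy)$.
\end{proof}

\subsection{Deformations of paths}\label{subsec3.3}

Let $\cZ$ be the space of sequences $z=(z_t)_{t\geq0}$ in $G$ starting at the identity. We identify it with $\bbR^\infty$ by the coordinates $(x_{0t},a_{0t})$, $t\geq1$. Let $\gam$ be the distribution on $\cZ$ of the lift of a standard Brownian motion. Fix the exponents
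\[
\max(2,q-1)<q_-<q,\quad q_+=q+1,\quad\alpha=\frac14+\frac1{2q_-}<\frac12,\quad b=\frac12\min(q,3)>1 .
\]
For an interval $J$ put
\[
\om_J(s,t)=|J|^{1/2}\min\big(1,(t-s)/|J|\big)^\alpha .
\]
Let $\om_J^\circ(s,t)$ be equal to $\om_J(s,t)$ if $s$ or $t$ is an interior point of $J$, and to $0$ otherwise. By the Kolmogorov criterion for rough paths (Theorem 3.1 in \cite{FH}) and scaling, every moment of $\max_{[s,t]\subset J}\|z_{st}\|/\om_J(s,t)$ under $\gam$ is bounded uniformly in $J$. The same is true with real $s,t$.

A vector $v\in\bbR^\infty$ is \emph{supported in} $J$ if its components vanish at all times $t$ that are not interior to $J$. Denoting by $\nabla_v$ the derivative at $z\in\cZ$ in the direction $v$, we set
\[
|v|_{z,J}=\max_{[s,t]\subset J}\Big(\frac{|\nabla_vx_{st}|}{\om_J(s,t)}+\frac{|\nabla_va_{st}|}{\om_J(s,t)^2}\Big).
\]
This is a seminorm in $v$. Given numbers $e_J\geq0$, put $\cE_\nu=\sum_Je_J(\om_J^\circ)^\nu$ for $\nu=1,2$. We say that $z\to z'$ \emph{with the costs} $e_J$ if for all $s<t$,
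\begin{equation}\label{cost}
|x_{st}-x'_{st}|\leq\cE_1(s,t),\qquad|a_{st}-a'_{st}|\leq\cE_2(s,t)+\cE_1(s,t)\,(|x|+\cE_1)^*(s,t).
\end{equation}

\begin{lemma}\label{rules}
{\rm (a)} If $z\to z'$ and $z'\to z''$, then $z\to z''$ with the sum of the costs.

{\rm (b)} Suppose that $z$ and $z'$ agree outside the interior of $J$ and that $\|z_{st}\|,\|z'_{st}\|\leq\Theta\om_J(s,t)$ for $[s,t]\subset J$. Then $z\to z'$ with the single cost $e_J=2\Theta+\Theta^2$.

{\rm (c)} Let $z^\theta$, $0\leq\theta\leq1$, have absolutely continuous coordinates with $\dot z^\theta=\sum_Jv_J^\theta$, where $v_J^\theta$ is supported in $J$. Then $z^0\to z^1$ with the costs $e_J=\int_0^1|v_J^\theta|_{z^\theta,J}\,d\theta$.
\end{lemma}
\begin{proof}
Assertion (a) follows from $|x'|+\cE_1'\leq|x|+\cE_1+\cE_1'$. Next, consider a change of $z$ in the interior of $J$. It does not affect $z_{st}$ unless $s$ or $t$ is interior to $J$. If $t$ is interior and $s<s'=\min J$, then $z_{ss'}$ is not affected, and
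\[
x_{st}=x_{ss'}+x_{s't},\qquad a_{st}=a_{ss'}+a_{s't}+\tfrac12x_{ss'}\wedge x_{s't}.
\]
The case where $s$ is interior and $t>\max J$ is symmetric. This proves (b). It also shows that for $v$ supported in $J$,
\[
|\nabla_vx_{st}|\leq|v|_{z,J}\,\om_J^\circ(s,t),\qquad|\nabla_va_{st}|\leq|v|_{z,J}\big((\om_J^\circ)^2+\om_J^\circ|x|^*\big)(s,t).
\]
Integrating the first bound along the curve gives $|x^\theta-x^0|\leq\cE_1$ for all $\theta$. Integrating the second one then gives (c).
\end{proof}

The next lemma says that a perturbation of $\gam$ which is invisible at the time $L$ can be produced by moving the path essentially only on the scale $L$. For a vector field $\Phi:\cZ\to\bbR^\infty$ we abbreviate $|\Phi(z)|_{z,[0,R]}$ by $|\Phi|_R$. A \emph{test function} is a smooth function of finitely many coordinates which is bounded together with its gradient.

\begin{lemma}\label{flux}
Let $1<r<\infty$, and let $f\in L^{2r}(\gam)$ depend only on $z_1,\dots,z_L$ and satisfy $E_\gam(f|z_L)=0$. Then there are vector fields $\Phi_R$, $R\geq2L$, supported in $[0,R]$, such that
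\[
\int\varphi f\,d\gam=\sum_R\int\nabla_{\Phi_R}\varphi\,d\gam
\]
for all test functions $\varphi$, and $\big\||\Phi_R|_R\big\|_{L^r(\gam)}\leq C_r(L/R)^2\|f\|_{L^{2r}(\gam)}$.
\end{lemma}
\begin{proof}
Let $B$ and $B'$ be standard Brownian motions on $[0,L]$ whose lifts have the same endpoint $z_L$ and which are conditionally independent given this endpoint. Take further standard Brownian motions $B''$ on $[0,L]$ and $U$ on $[L,\infty)$, $U_L=0$, independent of each other and of $(B,B')$. Set
\[
B^\theta=\begin{cases}B\cos\theta+B''\sin\theta,&0\leq\theta\leq\pi/2,\\-B'\cos\theta+B''\sin\theta,&\pi/2\leq\theta\leq\pi.\end{cases}
\]
Each $B^\theta$ is a Brownian motion, and this curve joins $B$ to $B'$. The discrepancy
\[
\exp(x_\theta+a_\theta)=z_L(B^\theta)^{-1}z_L(B)
\]
is trivial at $\theta=0$ and $\theta=\pi$. On each half of $[0,\pi]$ both $x_\theta$ and $a_\theta$ are trigonometric polynomials with coefficients built from Brownian increments and iterated integrals. By scaling, every moment of
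\[
\Xi=\sup_\theta\big(L^{-1/2}(|x_\theta|+|\dot x_\theta|)+L^{-1}(|a_\theta|+|\dot a_\theta|)\big)
\]
is bounded uniformly in $L$.

\emph{Compensating the discrepancy.} Given $R\geq2L$, divide $[R/2,R]$ into $d+1$ equal real intervals. Let $\psi_1,\dots,\psi_d$ be the tent functions of height $1$ on the first $d$ of them. Let $\psi_0$ increase linearly from $0$ to $1$ on the last one and be constant on both sides of it. Put $\zeta_j=\int U\,d\psi_j$, and let $A_R$ be the matrix with the columns $\zeta_1,\dots,\zeta_d$. For $j\geq1$ we have $\zeta_j=-\int\psi_j\,dU$. Hence the matrices $R^{-1/2}A_R$ are independent and identically distributed, with independent identically distributed centered Gaussian entries. Define $y_1,\dots,y_d\in\bbR^d$ as the rows of the matrix
\[
y=y_\theta=\tfrac12A_R^{-1}(a_\theta-\zeta_0\wedge x_\theta),
\]
and set $h_\theta=x_\theta\psi_0+\sum_{j=1}^dy_j\psi_j$. Then
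\[
\int U\wedge dh_\theta=\zeta_0\wedge x_\theta+A_Ry-(A_Ry)^*=a_\theta .
\]
Also $\int h_\theta\wedge dh_\theta=0$, because $h_\theta$ has a fixed direction on each of the $d+1$ intervals. Integrating by parts, we find that the area of $U+h_\theta$ over $[L,R]$ exceeds that of $U$ by $a_\theta+\frac12x_\theta\wedge U_R$. By (\ref{law}), adding $h_\theta$ multiplies the lift of $U$ at the time $R$ by $\exp(x_\theta+a_\theta)$ from the left.

Let $Z^{\theta,R}\in\cZ$ be the lift of $B^\theta$ followed by $U+h_\theta$. We have shown that $Z_t^{\theta,R}$ does not depend on $\theta$ for $t\geq R$. In other words, $\dot Z^{\theta,R}$ is supported in $[0,R]$. Moreover $h_0=h_\pi=0$.

\emph{Choosing the scale.} Let $R_*$ be the least $R\geq2L$ for which
\begin{equation}\label{good}
R^{-1/2}\sup_\theta(|x_\theta|+|\dot x_\theta|+|y_\theta|+|\dot y_\theta|)\leq1 .
\end{equation}
The left hand side is at most $C(L/R)^{1/2}\Xi_R(1+R^{1/2}|A_R^{-1}|)$, where every moment of $\Xi_R=\Xi(1+R^{-1/2}|\zeta_0|)$ is bounded. The norm of a row of $A_R^{-1}$ is the reciprocal of the distance from a column of $A_R$ to the span of the others. Therefore $P\{R^{1/2}|A_R^{-1}|>t\}\leq C/t$.

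If $R_*>R\geq2^nL$, then (\ref{good}) fails for each $R'=R,R/2,\dots,R/2^{n-1}$. In this case either one of the $\Xi_{R'}$ exceeds $(R/L)^{1/4}$, or all the $n$ independent variables $1+R'^{1/2}|A_{R'}^{-1}|$ exceed $c_n(R/L)^{1/4}$. Consequently
\begin{equation}\label{tail}
P\{R_*>R\}\leq C_n(L/R)^{n/4}\quad\mbox{for every }n .
\end{equation}

Put $Z^\theta=Z^{\theta,R_*}$ and $\Omega_R=\{R_*=R\}$. On $\Omega_R$ the variations of $h_\theta$ and $\dot h_\theta$ over $[s,t]\subset[L,R]$ are at most $C(t-s)R^{-1/2}\leq C\om_{[0,R]}(s,t)$. So for such intervals $|\dot x_{st}|\leq C\om_{[0,R]}(s,t)$, and $|\dot a_{st}|$ is at most $C\om_{[0,R]}(s,t)$ times the oscillation of $U+h_\theta$ on $[s,t]$. For $[s,t]\subset[0,L]$ the derivatives $\dot x_{st}$ and $\dot a_{st}$ are bounded linear combinations of increments and areas of the Brownian motions $(B,B'')$ and $(B',B'')$, and $\om_{[0,L]}\leq\om_{[0,R]}$. Intervals containing $L$ are split there by means of (\ref{law}). Thus every moment of $\bbI_{\Omega_R}|\dot Z^\theta|_{Z^\theta,[0,R]}$ is bounded, and (\ref{tail}) with the Cauchy--Schwarz inequality gives
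\begin{equation}\label{speed}
\big\|\bbI_{\Omega_R}|\dot Z^\theta|_{Z^\theta,[0,R]}\big\|_{4r}\leq C_r(L/R)^2 .
\end{equation}

\emph{The distribution of $Z^\theta$.} We claim that for each $\rho>1$ and each measurable $\phi\geq0$ on $\cZ$,
\begin{equation}\label{dens}
E\bbI_{\Omega_R}\phi(Z^\theta)\leq C_\rho\|\phi\|_{L^\rho(\gam)}.
\end{equation}
Condition on $B,B',B''$. Write $U=U^\perp+\sum_{j=1}^d\beta_j\psi_j$, where $\beta_j=\int\psi_j'\,dU/\int(\psi_j')^2dt$. The $\beta_j$ are independent Gaussian vectors with the covariance $cR\,\Id$, and they are independent of $U^\perp$. Since $\int\psi_j\,d\psi_i=0$ for $j\geq1$ and $i\geq0$, the vectors $\zeta_0,\dots,\zeta_d$, and hence $y$, depend on $U$ only through $U^\perp$. So, given $U^\perp$, adding $\sum y_j\psi_j$ is a constant shift of $(\beta_j)$. Adding $x_\theta\psi_0$ is a constant shift of $U$.

Now bound $\bbI_{\Omega_R}$ by the indicator of the event $|x_\theta|,|y_\theta|\leq\sqrt R$. On this event both shifts have bounded Cameron--Martin norms, so every moment of their densities is bounded. Apply the H\"older inequality with the exponent $\sqrt\rho$ to remove the first shift, and then once more to remove the second one. The lift of $B^\theta$ followed by $U$ has the distribution $\gam$, so averaging over $B,B',B''$ gives (\ref{dens}).

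\emph{The vector fields.} The path $Z^0$ has the distribution $\gam$, while $Z^\pi$ is a function of $(B',U)$ and $E(f(Z^0)|B',U)=0$. Hence
\[
\int\varphi f\,d\gam=Ef(Z^0)\big(\varphi(Z^0)-\varphi(Z^\pi)\big)=-\sum_R\int_0^\pi Ef(Z^0)\bbI_{\Omega_R}\nabla_{\dot Z^\theta}\varphi(Z^\theta)\,d\theta .
\]
The series converges absolutely by (\ref{speed}), since the coordinates of a vector $v$ supported in $[0,R]$ are bounded by $R|v|_{z,[0,R]}$. By (\ref{dens}), the vector measure
\[
S\mapsto-\int_0^\pi Ef(Z^0)\bbI_{\Omega_R}\bbI_S(Z^\theta)\dot Z^\theta\,d\theta
\]
on $\cZ$ has a density $\Phi_R$ with respect to $\gam$. This gives the required identity. By the convexity of the seminorm, for $\phi\geq0$,
\[
\int|\Phi_R|_R\,\phi\,d\gam\leq\int_0^\pi E|f(Z^0)|\,\bbI_{\Omega_R}|\dot Z^\theta|_{Z^\theta,[0,R]}\,\phi(Z^\theta)\,d\theta .
\]
Apply the H\"older inequality with the exponents $2r$, $4r$ and $4r/(4r-3)$. The last of them is smaller than $r'=r/(r-1)$. So (\ref{speed}) and (\ref{dens}) bound the right hand side by $C(L/R)^2\|f\|_{2r}\|\phi\|_{r'}$, and duality completes the proof.
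\end{proof}

\subsection{Replacing one step}\label{subsec3.4}

We need the superposition principle in $\bbR^\infty$ (Theorem 7.1 in \cite{AT}), which states the following. Let $P_\theta$, $0\leq\theta\leq1$, be a weakly continuous family of probability measures on $\bbR^\infty$. Let $v_\theta$ be a Borel vector field each coordinate of which is integrable with respect to $dP_\theta d\theta$. Suppose that $\frac d{d\theta}\int\varphi\,dP_\theta=\int\nabla_{v_\theta}\varphi\,dP_\theta$ for all test functions. Then there is a random curve $Z^\theta$ with absolutely continuous coordinates and marginals $P_\theta$ such that $\dot Z^\theta=v_\theta(Z^\theta)$ for almost all $\theta$.

Fix $C_0\geq2$. A \emph{germ} of duration $\ell=\ell(w)\geq0$ is a sequence $w=(w_0,\dots,w_\ell)$ in $G$ which starts at the identity and satisfies $\|w_{st}\|^2\leq C_0(t-s)$. Put $\mu(w)=\mu(w_\ell,\ell)$, and let $L(w)$ be the least dyadic number not smaller than $C_0\ell$. To continue a path \emph{by Brownian motion} means to append independent increments distributed according to $\gam$.

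\begin{proposition}\label{step}
Let a finite path $z_0,\dots,z_\sig$ in $G$ be given. Let $w,w'$ be random germs such that
\[
E\ell(w)^b+E\ell(w')^b\leq\la^b<\infty,\qquad E\mu(w)=E\mu(w'),\qquad P\{\ell(w')=0\}\geq\tfrac12 .
\]
Let $Y$ be the given path continued by $w$ and then by Brownian motion, and define $Y'$ in the same way from $w'$. Then $(w,Y)$ and $(w',Y')$ can be coupled so that $Y'\to Y$, with the costs
\[
e_L=\hat e_L+\Theta\bbI_{\{L=L(w)\}}+\Theta'\bbI_{\{L=L(w')\}}
\]
on the intervals $[\sig,\sig+L]$ and no other costs, where
\[
\|\hat e_L\|_{q_+}\leq C\min(1,\la/L)^b,\qquad E(\Theta^{q_+}|w)\leq C,\qquad E(\Theta'^{q_+}|w')\leq C .
\]
The constant $C$ depends only on $d,q,q_-$ and $C_0$.
\end{proposition}
\begin{proof}
We construct the paths for $\sig=0$. Attaching a fixed initial piece preserves the increments, so Lemma \ref{rules} applies to the longer paths in the same way.

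Write $k_L^w=k_L^{w_\ell,\ell}(z_L)$, regarded as a function on $\cZ$. Given $w$ and $Y$, resample $Y$ in the interior of $[0,L(w)]$ according to the conditional distribution of $\gam$ given $z_{L(w)}$. The resulting path $\tilde Y$ has, given $w$, the density $k^w_{L(w)}$ with respect to $\gam$. By Lemma \ref{heat} this density is bounded in $L^2(\gam)$. Hence the H\"older constants of $Y$ and $\tilde Y$ that appear in Lemma \ref{rules}(b), with $J=[0,L(w)]$, have bounded conditional moments of every order. So $\tilde Y\to Y$ with a cost $\Theta$ as required. In the same way $Y'\to\tilde Y'$ with a cost $\Theta'$.

It remains to couple the distributions of $\tilde Y'$ and $\tilde Y$. Their densities are $\rho_0=Ek^{w'}_{L(w')}$ and $\rho_1=Ek^w_{L(w)}$, where the expectations are over the germs. A germ of duration $0$ has $k_L^w=1$, and so $\rho_0\geq\frac12$. For $L\geq L(w)$ the semigroup property gives $E_\gam(k_L^w|z_{2L})=k_{2L}^w$, and Lemma \ref{heat} gives $\|k_L^w-1\|_r\leq C_r(\ell(w)/L)^{1/2}$. Telescoping, we obtain in every $L^r(\gam)$,
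\begin{equation}\label{tele}
\rho_1-\rho_0=\sum_L\big(f_L-E_\gam(f_L|z_{2L})\big),
\end{equation}
where
\[
f_L=Ek_L^w\bbI_{\{L(w)\leq L\}}-Ek_L^{w'}\bbI_{\{L(w')\leq L\}}.
\]

By Lemma \ref{heat}, the norm of $k_L^w\bbI_{\{L(w)\leq L\}}-1-P_L^{w_\ell,\ell}$ in $L^r(\gam)$ is at most $C(\ell/L)^{3/2}$ if $L\geq C_0\ell$, and at most $C\ell/L$ otherwise. In both cases it is at most $C(\ell/L)^b$. The terms $1+P_L$ have the same expectation for $w$ and $w'$, because $E\mu(w)=E\mu(w')$. Together with the obvious bound $\|f_L\|_r\leq C_r$, this gives
\[
\|f_L\|_r\leq C_r\min(1,\la/L)^b\quad\mbox{for all }r<\infty .
\]
Apply Lemma \ref{flux}, with $r=q_+$ and $2L$ in place of $L$, to each term of (\ref{tele}), and add the fields with the same $R$. Since $b<2$, we get fields $\Phi_R$ supported in $[0,R]$ such that
\[
\int\varphi\,(\rho_1-\rho_0)\,d\gam=\sum_R\int\nabla_{\Phi_R}\varphi\,d\gam,\qquad\big\||\Phi_R|_R\big\|_{q_+}\leq C\min(1,\la/R)^b .
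\]
Since $b>1$, each coordinate of $\sum_R\Phi_R$ converges absolutely in $L^1(\gam)$.

Set $\rho_\theta=(1-\theta)\rho_0+\theta\rho_1\geq(1-\theta)/2$. The superposition principle with $P_\theta=\rho_\theta\gam$ and $v_\theta=\sum_R\Phi_R/\rho_\theta$ yields a curve $Z^\theta$ whose ends are distributed as $\tilde Y'$ and $\tilde Y$. By Lemma \ref{rules}(c), $Z^0\to Z^1$ with the costs $\hat e_R=\int_0^1(|\Phi_R|_R/\rho_\theta)(Z^\theta)\,d\theta$. For $r=q_+$,
\[
\|\hat e_R\|_r\leq\int_0^1\Big(\int|\Phi_R|_R^r\,\rho_\theta^{1-r}d\gam\Big)^{1/r}d\theta\leq\big\||\Phi_R|_R\big\|_r\int_0^1\Big(\frac2{1-\theta}\Big)^{1-1/r}d\theta,
\]
and the last integral is finite. Finally, we glue the three couplings and use Lemma \ref{rules}(a).
\end{proof}

\subsection{Strong approximations}\label{subsec3.5}

For a martingale $M$ and a Brownian motion $B$ set
\begin{align*}
\bbM(s,t)&=\Big(M_t-M_s,\sum_{s<i<j\leq t}D_i\otimes D_j\Big),\\
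\bbB(s,t)&=\Big(B_t-B_s,\int_s^t(B_v-B_s)\otimes dB_v\Big),
\end{align*}
with the It\^o integral.

\begin{theorem}\label{strong}
If a martingale $M$ satisfies (\ref{mart}) with $q>2$, then an extension of the probability space carries a Brownian motion $B$ with the covariance matrix $\vs$ such that $\bbM\approx\bbB$.
\end{theorem}

\begin{proof}
\emph{Step 1: normalization.} Write $M=M'+M''$, where $M''$ is the orthogonal projection of $M$ onto the kernel of $\vs$. Both parts satisfy (\ref{mart}), the second one with the zero matrix. By Lemma \ref{bdg} the increments of $M''$ are small, and the quadratic variations satisfy $\sqrt{Q'}=O_q(m^{1/2})$ and $\sqrt{Q''}=O_q(m^{1/q})$. The second levels of $\bbM$ and $\bbM'$ differ by three iterated sums, each having at least one factor from $M''$. For such a sum $A$ the Burkholder and Cauchy--Schwarz inequalities give
\[
\|A^*(I)\|_{q/2}\leq C\|\sqrt{Q(I)}\|_q\,\|\sqrt{Q''(I)}\|_q .
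\]
Hence $A=O_{q/2}(m^{1/2+1/q})$ and $\bbM\approx\bbM'$. This finishes the proof if $\vs=0$. Otherwise, after a linear change of variables in the range of $\vs$, we may assume that $\vs=\Id$. Subtracting a constant matrix from all the $u_k$, we may also assume that $Eu_0=0$.

\emph{Step 2: blocks.} We use blocks of random lengths, chosen so that a large increment is followed by a long block. Let $\ve>0$ be a small constant. Put $\sig_0=0$ and $\ell_{-1}=0$, let $g_0$ be the identity, and let $\cG_{-1}$ be trivial. Recursively, with $\cG_i=\cF_{\sig_i}$ and $g_i=X_{\sig_{i-1}\sig_i}$ for $i\geq1$, define for $i\geq0$
\begin{gather*}
n_i=1+|u_{\sig_i}|+\ve(\ell_{i-1}+\|g_i\|^2),\qquad\la_i=\big(E(n_i^{q/2}|\cG_{i-1})\big)^{2/q},\\
\ell_i=\lceil n_i+\la_i\rceil,\qquad\sig_{i+1}=\sig_i+\ell_i .
\end{gather*}
Each $\sig_i$ is a $\cG_{i-1}$-measurable stopping time. So the conditional expectations given $\cG_{i-1}$ used here and below can be computed on the events $\{\sig_i\leq N\}$, and they are finite. We have
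\begin{equation}\label{lam}
1+\ve\ell_{i-1}\leq\la_i\leq\ell_i,\qquad E(\ell_i^{q/2}|\cG_{i-1})\leq(3\la_i)^{q/2}.
\end{equation}
We claim that for small $\ve$,
\begin{equation}\label{blocks}
\Lambda:=E\sum_{i:\,\sig_i\leq N}\ell_i^{q/2}\leq CN .
\end{equation}
Indeed, (\ref{lam}) gives $\Lambda\leq CE\sum_{\sig_i\leq N}n_i^{q/2}$. Applying Lemma \ref{bdg} to the stopping times $\sig_{i-1}\wedge N$ and $\sig_i\wedge N$, we obtain
\[
\Lambda\leq CN+C\ve^{q/2}E\sum_{i\geq0}(\sig_{i+1}\wedge N-\sig_i\wedge N)^{q/2},
\]
with $C$ independent of $\ve\leq1$. The last expectation is finite and at most $\Lambda$, and (\ref{blocks}) follows. We fix such an $\ve$.

\emph{Step 3: a delayed path.} Write $g_i=\exp(x_i+a_i)$ and define $Y\in\cZ$ by
\[
Y_{\sig_i+t}=Y_{\sig_i}\exp\big(\tfrac t{\ell_i}(x_i+a_i)\big),\qquad0\leq t\leq\ell_i .
\]
So $Y$ repeats the block increments of $X$ one block later. Inside a block $J_i=[\sig_i,\sig_{i+1}]$ we have $\|Y_{st}\|^2\leq(t-s)/\ve$.

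Let $h(I)$ be the maximum of $\|X_{st}\|+\|Y_{st}\|$ over those $[s,t]\subset I$ which lie in one block. For nonoverlapping $I\subset[0,N]$, the sum of $h(I)^q$ is at most a constant times the sum over $i$ of the $q$-th powers of the homogeneous $q$-variations of $X$ and $Y$ on $J_i\cap[0,N]$. By Lemma \ref{bdg} and (\ref{blocks}), $h$ is small.

Suppose that the points of the grid in $[s,t]$ are $\sig_j,\dots,\sig_{k+1}$ with $k\geq j$. Then
\[
X_{st}=X_{s\sig_j}X_{\sig_j\sig_k}X_{\sig_kt},\qquad Y_{st}=Y_{s\sig_{j+1}}X_{\sig_j\sig_k}Y_{\sig_{k+1}t},
\]
and the four outer factors have size at most $2h(s,t)$. If $[s,t]$ contains at most one point of the grid, then $\|X_{st}\|,\|Y_{st}\|\leq2h(s,t)$. By Lemma \ref{trim}, $X\approx Y$.

\emph{Step 4: successive replacements.} The matrix $u_{\sig_i}$ measures the excess of the future conditional covariance. We account for it by a random germ $c_i$, defined with the help of additional independent randomness. With probability $\frac12$ it has duration $0$. Otherwise it is the straight segment of duration $\ell_i$ with the increment $(3\ell_i\Id+2u_{\sig_i})^{1/2}\zeta$, where $\zeta$ is uniform on $\{-1,1\}^d$. The square root exists because $|u_{\sig_i}|\leq\ell_i$. Let $c_{-1}$ have duration $0$. Let $w_i$ be the piece of $Y$ over $J_i$, started from the identity and followed by $c_i$. All these are germs for a suitable $C_0=C_0(d,\ve)$. By the symmetry of $\zeta$,
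\[
E(\mu(c_i)|\cG_i)=(0,0,u_{\sig_i}+\ell_i\Id),\qquad E(\mu(w_i)|\cG_i)=(x_i,a_i,x_i\otimes x_i+u_{\sig_i}).
\]
The increment and the area of $X$ counted from $\sig_{i-1}$ are martingales. So optional stopping and (\ref{mart}) give
\begin{equation}\label{match}
E(\mu(w_i)|\cG_{i-1})=E(\mu(c_{i-1})|\cG_{i-1}).
\end{equation}
For $i=0$ both sides vanish, since $Eu_0=0$.

Put $\Upsilon_i=(g_i,\ell_i,u_{\sig_i},\la_{i+1})$, and let $\cH_i\subset\cG_i$ be generated by $\Upsilon_0,\dots,\Upsilon_i$. Then (\ref{lam}) and (\ref{match}) remain true with $\cH_{i-1}$ in place of $\cG_{i-1}$. We construct paths $Y^i$, $i\geq-1$, with the following conditional distribution given $\cH_i$: the path $Y^i$ coincides with $Y$ on $[0,\sig_{i+1}]$, and it is continued by $c_i$ and then by Brownian motion. In particular, $Y^{-1}$ has the distribution $\gam$.

Given $\cH_{i-1}$, the paths $Y^i$ and $Y^{i-1}$ are distributed as the paths $Y$ and $Y'$ of Proposition \ref{step}, with $\sig=\sig_i$, $w=w_i$, $w'=c_{i-1}$ and $\la=C\la_i$. The assumptions of that proposition hold by (\ref{lam}) and (\ref{match}). Its conclusions are Borel conditions on a joint distribution, so by the Jankov--von Neumann selection theorem the coupling can be chosen measurably in $\Upsilon_0,\dots,\Upsilon_{i-1}$.

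Suppose that these data and $Y^{i-1}$ have been constructed. We sample $w_i$, $Y^i$ and the costs $e_{iL}$ from the coupling, conditionally on $Y^{i-1}$. Then we sample $\Upsilon_i$ from its conditional distribution given $w_i$ and $\Upsilon_0,\dots,\Upsilon_{i-1}$. By induction, $(\Upsilon_0,\dots,\Upsilon_i,Y^i)$ has the prescribed distribution. Thus the whole sequence $(\Upsilon_i)$ has its original distribution, and we can transfer the construction to an extension of the original probability space. On a further extension, $Y^{-1}$ is the lift at integer times of a standard Brownian motion $B$.

For every $n$ we have $Y^{-1}\to Y^n$ with the costs $e_{iL}$, $i\leq n$, on the intervals $[\sig_i,\sig_i+L]$. Also $Y^n=Y$ on $[0,\sig_{n+1}]$. For $I=[s,t]$ put
\[
H(I)=\sum_L\sqrt L\,\min(1,|I|/L)^{1/q_-}\sum_{i:\ s\text{ or }t\,\in(\sig_i,\sig_i+L)}e_{iL}.
\]
Since $\alpha\geq1/q_-$ and $2\alpha=\frac12+1/q_-$, we have $\cE_1\leq H$ and $\cE_2\leq|I|^{1/2}H$. By (\ref{cost}), the increments of $Y^{-1}$ and $Y$ over $I$ differ by at most $H$, and their areas differ by at most $H\cdot(|I|^{1/2}+|B_t-B_s|^*+H^*)$. Therefore $Y^{-1}\approx Y$, provided that $H$ is small.

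\emph{Step 5: $H$ is small.} Fix $N$. Set
\[
\Psi(x)=x^{q_-}+x^{q_+},\qquad\bar e_{jL}=\sum_{i:\ \sig_i<N,\ jL\leq\sig_i<(j+1)L}e_{iL},\qquad\pi_{iL}=\min(1,\ell_i/L).
\]
The weights $\pi_{iL}$ of the terms of $\bar e_{jL}$ add up to at most $2$. So for $r=q_\pm$ the H\"older inequality gives
\[
\sum_j\bar e_{jL}^{\,r}\leq2^{r-1}\sum_{i:\,\sig_i<N}e_{iL}^r\pi_{iL}^{1-r}.
\]
We have $\pi_{iL}\geq\min(1,\la_i/L)$. Moreover $L(w_i),L(c_{i-1})\leq C\ell_i$, so $\pi_{iL}$ is bounded below at these two scales. Proposition \ref{step} and (\ref{lam}) now give
\[
\sum_LL^{q/2}E(e_{iL}^r\pi_{iL}^{1-r}|\cH_{i-1})\leq C\la_i^{q/2}+C\sum_LL^{q/2}\min(1,\la_i/L)^{1+r(b-1)}\leq C\la_i^{q/2}.
\]
Here we used that $1+r(b-1)>q/2$, which follows from $r>q-2$ when $b=3/2$, and from $r>1$ when $b=q/2$. Since $\{\sig_i<N\}\in\cH_{i-1}$, we conclude from (\ref{blocks}) that
\begin{equation}\label{total}
E\sum_L\sum_jL^{q/2}\Psi(\bar e_{jL})\leq CN .
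\end{equation}

Next, for any numbers $x_L\geq0$,
\begin{equation}\label{elem}
\Big(\sum_L\sqrt L\,x_L\Big)^q\leq C\sum_LL^{q/2}\Psi(x_L).
\end{equation}
Indeed, if $A$ denotes the sum on the right, then $\sqrt L\,x_L\leq A^{1/q}(A^{2/q}/L)^{(q/r-1)/2}$ for both $r=q_\pm$. One of the two exponents is positive and the other is negative. Summing the smaller of the two bounds over dyadic $L$ gives (\ref{elem}).

For $I\subset[0,N]$, the inner sum in $H(I)$ is at most the sum of the $\bar e_{jL}$ over those $j$ for which $I$ has an endpoint in $(jL,(j+2)L)$. There are at most four such $j$. Conversely, for fixed $j$ and $L$, the numbers $\min(1,|I|/L)$ add up to at most $4$ over any nonoverlapping intervals $I$ with this property. Finally, $\Psi(\pi^{1/q_-}x)\leq\pi\Psi(x)$ for $0\leq\pi\leq1$. So (\ref{elem}) yields
\[
\max_\cP\sum_{I\in\cP}H(I)^q\leq C\sum_L\sum_jL^{q/2}\Psi(\bar e_{jL}),
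\]
and $H$ is small by (\ref{total}).

\emph{Step 6: conclusion.} We have proved that $X\approx Y\approx Y^{-1}$. The second levels of $\bbM$ and $\bbB$ are obtained from those of $X$ and $Y^{-1}$ by subtracting $\frac12\sum_{s<k\leq t}D_k\otimes D_k$ and $\frac12(t-s)\Id$, respectively. Now
\[
\sum_{s<k\leq t}(D_k\otimes D_k-\Id)=u_s-u_t+\sum_{s<k\leq t}(D_k\otimes D_k+u_k-u_{k-1}-\Id).
\]
By (\ref{mart}), $u_s-u_t=O_{q/2}(m^{2/q})$, and Lemma \ref{sumlem}(a) with $r=q/2$ applies to the last sum. Hence $\bbM\approx\bbB$.
\end{proof}

\section{Discrete time case estimates}\label{sec4}

We write $\Sig=(\Sig^{(1)},\Sig^{(2)})$ and $\bbW=(\bbW^{(1)},\bbW^{(2)})$. We denote by $X^\Gam$ the result of adding $(t-s)\Gam$ to the second level of $X(s,t)$, so that $\bbW=\bbB^\Gam$ when $B=\cW$.

\begin{proposition}\label{gordin}
Under {\rm (A$_q$)} the martingale $M_k=\sum_{i\geq0}E_k\xi(i)$ satisfies (\ref{mart}), and $\Sig\approx\bbM^\Gam$.
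\end{proposition}

Together with Theorem \ref{strong}, this gives a Brownian motion $\cW$ such that
\begin{equation}\label{two}
\Sig\approx\bbW .
\end{equation}
The rest of this section is the proof of the proposition.

\subsection{Conditional covariances}

Put $\bar\vr(l)=\sum_{j\geq l}\vr(j)$, which is a summable sequence. The variables
\begin{equation}\label{chi}
\chi_k=M_k-\Sig^{(1)}(0,k)=\sum_{i\geq k}E_k\xi(i)-\sum_{0\leq i<k}(\xi(i)-E_k\xi(i))
\end{equation}
are bounded in $L^q$ by (\ref{A1}). Hence so are the differences $D_{k+1}=\xi(k)+\chi_{k+1}-\chi_k$, and $\Sig^{(1)}-\bbM^{(1)}=\chi_s-\chi_t$ is small. For $h\leq k\leq t$ we also have
\begin{equation}\label{chi2}
\|E_h\chi_k\|_q\leq\bar\vr(k-h),\qquad\|\chi_k-E_t\chi_k\|_q\leq\bar\vr(t-k+1).
\end{equation}

Set $c(i,j)=E(\xi(i)\otimes\xi(j))$ and $c_k(i,j)=E_k(\xi(i)\otimes\xi(j))-E_k\xi(i)\otimes E_k\xi(j)$. For $i\leq j$ and all $k$,
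\begin{equation}\label{cov1}
|c(i,j)|+\|c_k(i,j)\|_{q/2}\leq C\vr([(j-i)/2]).
\end{equation}
To see this, replace $\xi(i)$ by $E_h\xi(i)$ with $h=i+[(j-i)/2]$, which costs $C\vr(h-i)$. If $h\leq k$, the conditional covariance then vanishes. If $h>k$, it does not change when $\xi(j)$ is replaced by $E_h\xi(j)$, whose norm is at most $\vr(j-h)$. The latter argument also applies to $c(i,j)$. In particular, $\sum_ll|c(0,l)|<\infty$. Furthermore, for $i\leq j$, (\ref{A1}) and (\ref{A2}) give
\begin{equation}\label{cov2}
\|c_k(i,j)-\bbI_{\{i\geq k\}}c(i,j)\|_{q/2}\leq C\vr(|i-k|).
\end{equation}
Since $\sum_{l,n\geq0}\min(\vr(l),\vr([n/2]))<\infty$, the bounds (\ref{cov1}) and (\ref{cov2}) show that the symmetric matrices
\[
u_k=\sum_{i,j\geq0}\big(c_k(i,j)-\bbI_{\{\min(i,j)\geq k\}}c(i,j)\big)
\]
are given by absolutely convergent series and are bounded in $L^{q/2}$. By stationarity $\sum_{\min(i,j)<k}c(i,j)=k\vs$. Therefore
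\[
M_k\otimes M_k+u_k-k\vs=\sum_{i,j\geq0}\big(E_k(\xi(i)\otimes\xi(j))-c(i,j)\big).
\]
The right hand side is a martingale, and (\ref{mart}) follows.

\subsection{Iterated sums}

Summation by parts gives
\begin{equation}\label{parts}
\begin{split}
\Sig^{(2)}(s,t)={}&\bbM^{(2)}(s,t)+(t-s)\Gam+A(s,t)\\
&+\chi_s\otimes(M_t-M_s)-\Sig^{(1)}(s,t)\otimes\chi_t,
\end{split}
\end{equation}
where $A(s,t)=\sum_{s\leq k<t}\zeta_k$ and $\zeta_k=\xi(k)\otimes\chi_{k+1}-\chi_k\otimes D_{k+1}-\Gam$. The last two terms of (\ref{parts}) are $O_{q/2}(m^{1/2+1/q})$. So it suffices to check the assumptions of Lemma \ref{sumlem}(b) for $A$ with $r=q/2$.

The $\zeta_k$ are bounded in $L^{q/2}$. By (\ref{A1}) and (\ref{chi2}), $\|\zeta_k-E_t\zeta_k\|_{q/2}\leq C\bar\vr(t-k)$ for $t>k$. Hence $A(s,t)-E_tA(s,t)$ is bounded in $L^{q/2}$.

To bound $E_sA(s,t)$ we apply $E_s$ to the other terms of (\ref{parts}). Clearly $E_s\bbM^{(2)}(s,t)=0$. Next,
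\begin{multline*}
E_s\Sig^{(2)}(s,t)-(t-s)\Gam=\sum_{s\leq i<j<t}\big(c_s(i,j)-c(i,j)+E_s\xi(i)\otimes E_s\xi(j)\big)\\
-\sum_{s\leq i<t\leq j}c(i,j),
\end{multline*}
and this is bounded in $L^{q/2}$ by (\ref{A1}), (\ref{cov1}) and (\ref{cov2}). By (\ref{chi2}), the same is true for
\[
E_s\big(\chi_s\otimes(M_t-M_s)\big)=\sum_{s<k\leq t}E_s\big((\chi_s-E_{k-1}\chi_s)\otimes D_k\big).
\]
Finally, for $s\leq k<t$ and $h=k+[(t-k)/2]$,
\[
E_s(\xi(k)\otimes\chi_t)=E_s\big((\xi(k)-E_h\xi(k))\otimes\chi_t\big)+E_s\big(E_h\xi(k)\otimes E_h\chi_t\big).
\]
The $L^{q/2}$-norm of this expression is at most $C\bar\vr([(t-k)/2])$, and these bounds have a bounded sum over $k$. This proves Proposition \ref{gordin}.\qed

\section{Continuous time case}\label{sec5}
\subsection{Straightforward setup}\label{subsec5.1}

We show that (\ref{two}) holds in both continuous time setups. Put $T_k=k$ in the setup of Theorem \ref{thm3}, and in both cases let $Z(s,t)=\Sig(T_s,T_t)$. Then
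\[
Z(s,t)=\Big(\sum_{s\leq k<t}\eta(k),\ \sum_{s\leq i<j<t}\eta(i)\otimes\eta(j)+\sum_{s\leq k<t}F(k)\Big).
\]
Apply Proposition \ref{gordin} to $\eta$ and Lemma \ref{sumlem}(b) to $F(k)-EF(0)$. We obtain a martingale $M$ satisfying (\ref{mart}), and then by Theorem \ref{strong} a Brownian motion $B$, such that
\begin{equation}\label{ZM}
Z\approx\bbM^\Gam\quad\mbox{and}\quad\bbM\approx\bbB,
\end{equation}
with $\Gam$ given by (\ref{Gam}). In the setup of Theorem \ref{thm3} we have $Z=\Sig$, so (\ref{two}) holds with $\cW=B$.

\subsection{Suspension construction}\label{subsec5.2}

Here $T_k-k$ is in general of the order $\sqrt k$, and using $B$ itself would cost $N^{1/4}$. Instead we apply Theorem \ref{strong} once more, to a time changed martingale.

Call a nondecreasing random map $n$ of the nonnegative integers to themselves a \emph{clock} if $n(0)=0$, its increments are bounded by a constant, and it takes each value at most a constant number of times. Set $(X\circ n)(s,t)=X(n(s),n(t))$, which is understood to be zero when $n(s)=n(t)$. A clock maps nonoverlapping intervals in $[0,N]$ to nonoverlapping intervals in $[0,CN]$. It maps each $I_{m,j}$ into some $I_{m',j'}$, where $m'/m$ is a constant, $j'\leq Cj$, and each $j'$ occurs a bounded number of times. So composition with a clock preserves smallness, the bounds $O_r(m^\ka)$ and the relation $\approx$.

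Choose $c\leq1$ with $c\leq T_{k+1}-T_k\leq1/c$. Then $n(t)=\max\{k:T_k\leq t\}$ is a clock, and
\[
\Sig(s,t)=\Sig(T_{n(s)},s)^{-1}\,Z(n(s),n(t))\,\Sig(T_{n(t)},t).
\]
The sizes of the outer factors are bounded by a constant times the integrals of $|\xi|$ over the excursions with the numbers $n(s)$ and $n(t)$. So $\Sig\approx Z\circ n$ by Lemma \ref{trim}. Lemma \ref{sumlem}(b), applied to $\tau(k)-\bar\tau$, gives $n(t)-n(s)-(t-s)=O_q(m^{1/2})$. Hence by (\ref{ZM}),
\begin{equation}\label{s1}
\Sig\approx(\bbM\circ n)^\Gam .
\end{equation}

Next we replace $n$ by a clock which consists of stopping times. Put
\[
\hat T_k=k+\sum_{j\geq0}E_k(\tau(j)/\bar\tau-1).
\]
Then $\hat T_k-k$ is a martingale, and $\hat T_k-T_k$ is bounded in $L^q$, as in (\ref{chi}). Let $T_0'=0$, and let $T'_{k+1}$ be the point of the real interval $[T_k'+c/2,T_k'+2/c]$ nearest to $\hat T_{k+1}$. The sequence $T'$ is adapted. If $T'_{k+1}>\hat T_{k+1}$ then $T'$ has made its smallest possible step, and if $T'_{k+1}<\hat T_{k+1}$ it has made the largest one. It follows that $\delta_k=|T_k'-T_k|$ satisfies
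\[
\delta_{k+1}\leq\max(|\hat T_{k+1}-T_{k+1}|,\ \delta_k-c/2).
\]
Thus $\delta_k\leq\max_{j\leq k}(|\hat T_j-T_j|-c(k-j)/2)$, and
\[
E\sum_{k\leq N}\delta_k^{q-1}\leq CE\sum_{j\leq N}(1+|\hat T_j-T_j|^q)\leq CN .
\]
The bounded stopping times $\hat n(t)=\min\{k:T_k'\geq t\}$ form a clock, and
\begin{equation}\label{clocks}
|T_{\hat n(t)}-t|+|\hat n(t)-n(t)|\leq C(1+\delta_{\hat n(t)}).
\end{equation}

Fix $\rho\in(\frac12,1-\frac1q)$. Every moment of
\[
H_k=\sup_{l\ne k}|k-l|^{-\rho}\|\bbB(\min(k,l),\max(k,l))\|
\]
is bounded uniformly in $k$. The increment of $\bbB$ between $n(t)$ and $\hat n(t)$ has size at most $\zeta_t=CH_{\hat n(t)}(1+\delta_{\hat n(t)})^\rho$. Since $\rho q<q-1$, Young's inequality gives $E\sum_{t\leq N}\zeta_t^q\leq CN$. By Lemma \ref{trim} and (\ref{ZM}),
\begin{equation}\label{s2}
\bbM\circ n\approx\bbB\circ n\approx\bbB\circ\hat n\approx\bbM\circ\hat n .
\end{equation}

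Now consider the martingale $M_t'=M_{\hat n(t)}$ with the filtration $\cF_{\hat n(t)}$. The second levels of $\bbM\circ\hat n$ and $\bbM'$ differ by the sum of the martingale differences $\bbM^{(2)}(\hat n(k),\hat n(k+1))$, each of which has a bounded number of terms. So $\bbM\circ\hat n\approx\bbM'$ by Lemma \ref{sumlem}(a).

The process $M_k\otimes M_k+u_k-\hat T_k\vs$ is a martingale. By optional stopping, $M'$ satisfies the identity in (\ref{mart}) with
\[
u_t'=u_{\hat n(t)}+(t-\hat T_{\hat n(t)})\vs .
\]
The moment bound in (\ref{mart}) follows from (\ref{clocks}), because $q-1>q/2$. Theorem \ref{strong} applied to $M'$ gives a new Brownian motion $\cW$ with $(\bbM')^\Gam\approx\bbW$. In view of (\ref{s1}) and (\ref{s2}), this proves (\ref{two}) in the setup of Theorem \ref{thm4}.

\section{Multiple iterated sums and integrals}\label{sec6}
\subsection{Higher rank estimates}\label{subsec6.1}

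From now on $s$ and $t$ are real, and the three setups are treated together. Both $\Sig^{(\nu)}$ and $\bbW^{(\nu)}$ satisfy the Chen relations
\begin{equation}\label{chen}
X^{(\nu)}(s,t)=\sum_{k=0}^\nu X^{(k)}(s,v)\otimes X^{(\nu-k)}(v,t),\qquad s\leq v\leq t,\quad X^{(0)}=1 .
\end{equation}
For $\rho<\frac12$, all moments of $\sup_{0\leq s<t\leq1}|\bbW^{(\nu)}(s,t)|/(t-s)^{\nu\rho}$ are finite. For these standard facts see, for instance, Section 7 of \cite{Ki}. For an interval $I$ with integer endpoints put
\[
\Delta_\nu(I)=\|\Sig^{(\nu)}-\bbW^{(\nu)}\|_{\infty,I},\qquad W_\nu(I)=\|\bbW^{(\nu)}\|_{\infty,I},\qquad\ka_\nu=\frac{\nu-1}2+\frac1q .
\]
By scaling, $W_\nu=O_r(m^{\nu/2})$ for every $r$.

Fix $\nu$ and $p>2$, and set
\[
h_k=\max_{1\leq j\leq\max(\nu,2)}\big(\|\Sig^{(j)}\|_{p/j,[k,k+1]}+\|\bbW^{(j)}\|_{p/j,[k,k+1]}\big)^{1/j}.
\]
The quantity $|\Sig^{(j)}(s,t)|$ is at most the $j$-th power of the corresponding sum or integral of $|\xi|$. Together with the H\"older bound for $\bbW^{(j)}$, this gives
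\begin{equation}\label{unit}
E\sum_{k<N}h_k^q\leq CN .
\end{equation}

\begin{proposition}\label{high}
If (\ref{two}) holds, then $\Delta_\nu=O_{q/\nu}(m^{\ka_\nu})$ for every $\nu\geq1$.
\end{proposition}
\begin{proof}
For $\nu=1,2$ and integer $s,t$ this is contained in (\ref{two}). Passing to real $s,t\in I$ multiplies $\Sig$ and $\bbW$ on both sides by elements of $\bbT$ of size at most $C\max_{k\in I}h_k$. By (\ref{unit}) and the estimate in the proof of Lemma \ref{trim}, the bounds persist.

Let $\nu\geq3$ and assume the result for the lower levels. If $I'$ and $I''$ are the halves of $I=I_{m,j}$, then (\ref{chen}) gives
\begin{equation}\label{rec}
\Delta_\nu(I)\leq\Delta_\nu(I')+\Delta_\nu(I'')+\sum_{k=1}^{\nu-1}\Delta_k(I)\big(2W_{\nu-k}(I)+\Delta_{\nu-k}(I)\big).
\end{equation}
Put $r=q/\nu$. Since $\ka_k+(\nu-k)/2=\ka_\nu$ and $\ka_j\leq j/2$, the last sum is $O_r(m^{\ka_\nu})$. Set $\bar r=\min(1,r)$ and
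\[
a_m=\sup_{n\geq1}\Big(\frac1n\sum_{j<n}E\Delta_\nu([jm,(j+1)m])^r\Big)^{\bar r/r}.
\]
Then $a_1<\infty$ by (\ref{unit}), and (\ref{rec}) gives $a_{2m}\leq2a_m+Cm^{\ka_\nu\bar r}$. We have $\ka_\nu>1$ because $\nu\geq3$, and $\ka_\nu r>1$ because $q>2$. Hence $a_m\leq Cm^{\ka_\nu\bar r}$. One more application of (\ref{rec}) gives the bound for the intervals $I_{m,j}$.
\end{proof}

\subsection{Completing proofs of main results}\label{subsec6.2}

We prove Theorems \ref{thm1}, \ref{thm3} and \ref{thm4}, with the Brownian motion from (\ref{two}). First let $2<p\leq q$, and consider any partition of $[0,N]$. Those of its intervals which lie in one of the intervals $[k,k+1]$ contribute at most $C\sum_{k<N}h_k^p$ to the sum of $|\Sig^{(\nu)}-\bbW^{(\nu)}|^{p/\nu}$. To every other interval $[s,t]$ assign the least dyadic $m\geq t-s$ and the index $j=[s/m]$. Then $[s,t]\subset I_{m,j}$, and each pair $(m,j)$ is assigned to at most two intervals. Hence
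\[
\|\Sig^{(\nu)}-\bbW^{(\nu)}\|^{p/\nu}_{p/\nu,[0,N]}\leq C\sum_{k<N}h_k^p+2\sum_{m\leq2N}\ \sum_{0\leq j<N/m}\Delta_\nu(I_{m,j})^{p/\nu}.
\]
Take the norm in $L^{q/p}$. By the Minkowski and Jensen inequalities, (\ref{unit}) and Proposition \ref{high},
\[
\Big(E\|\Sig^{(\nu)}-\bbW^{(\nu)}\|^{q/\nu}_{p/\nu,[0,N]}\Big)^{p/q}\leq CN\sum_{m\leq2N}m^{p\ka_\nu/\nu-1}.
\]
The sum is over dyadic $m$. So for $\ka_\nu\ne\nu/p$,
\begin{equation}\label{final}
\Big(E\|\Sig^{(\nu)}-\bbW^{(\nu)}\|^{q/\nu}_{p/\nu,[0,N]}\Big)^{\nu/q}\leq CN^{\max(\nu/p,\,\ka_\nu)},
\end{equation}
and for $\ka_\nu=\nu/p$ the same holds with the additional factor $(\log N)^{\nu/p}$.

When $\nu=1$, the equality $\ka_\nu=\nu/p$ means that $p=q$, and then the logarithm is not needed. Indeed, the $q$-th power of the $q$-variation on $[0,N]$ is bounded, up to a constant factor, by its analogue for integer partitions plus $\sum_{k<N}h_k^q$. The expectation of this analogue is $O(N)$, because $\Sig^{(1)}-\bbW^{(1)}$ is small.

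For $p=q$ the exponent in (\ref{final}) equals $\ka_\nu$, and there is no logarithm for any $\nu$. The variation decreases as $p$ increases, so (\ref{final}) holds for $q<p\leq\infty$ as well. Finally,
\[
\|\bbS_N^{(\nu)}-\bbW_N^{(\nu)}\|_{p/\nu,[0,T]}\leq N^{-\nu/2}\|\Sig^{(\nu)}-\bbW^{(\nu)}\|_{p/\nu,[0,\lceil NT\rceil]}
\]
and $\frac\nu2-\max(\frac\nu p,\ka_\nu)=\min(\nu(\frac12-\frac1p),\frac12-\frac1q)$. This completes the proof of the three theorems.\qed

\subsection{Lower bounds}\label{subsec6.3}

We now prove Theorem \ref{thm2}. If $\vs\neq0$, then $\bbW^{(\nu)}(0,t)$, $t>0$, is not almost surely zero, since its component in the $\nu$-th Wiener chaos does not vanish.

(i) We have $\Sig^{(\nu)}(k,k+\frac12)=0$ for integer $k$. So under any coupling,
\[
\|\Sig^{(\nu)}-\bbW^{(\nu)}\|^{p/\nu}_{p/\nu,[0,NT]}\geq\sum_{0\leq k<[NT]}|\bbW^{(\nu)}(k,k+\tfrac12)|^{p/\nu}.
\]
The terms on the right are independent and identically distributed with a positive mean. The assertion follows from the law of large numbers.

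(ii) We may assume that $\ve_N\geq1/\log N$ for large $N$. Choose $N_j\to\infty$ so fast that $\sum_j\ve_{N_j}^{q/2}<\infty$, that $\sum_j1/N_j\leq\frac12$, and that the numbers $x_j=\ve_{N_j}^{1/2}N_j^{1/q}$ increase strictly and exceed $1$. Let the $\xi(k)$ be independent and symmetric, with $|\xi(k)|=x_j$ with probability $1/N_j$ and $|\xi(k)|=1$ otherwise. Then $\xi(k)\in L^q$ and $\vs>0$.

By Theorem \ref{thm1}, $k^{-(\nu-1)/2}\Sig^{(\nu-1)}(0,k)$ converges in distribution to $\bbW^{(\nu-1)}(0,1)$; for $\nu=1$ both are equal to $1$. Let $N=N_j$ be large, and for $NT/2\leq k<[NT]$ consider the events
\[
\Omega_k=\big\{|\Sig^{(\nu-1)}(0,k)|\geq cN^{(\nu-1)/2},\ |\xi(k)|=x_j,\ |\xi(i)|\neq x_j\mbox{ for }k<i<[NT]\big\}.
\]
They are disjoint. For small $c>0$, independence gives $P(\Omega_k)\geq c'/N$ with $c'>0$ not depending on $j$ and $k$. So the probability of their union is bounded away from zero.

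The function $t\mapsto\Sig^{(\nu)}(0,t)$ has the jump $\Sig^{(\nu-1)}(0,k)\xi(k)$ at $t=k+1$, while $\bbW^{(\nu)}(0,t)$ is continuous. Therefore on $\Omega_k$, under any coupling,
\[
\|\bbS_N^{(\nu)}-\bbW_N^{(\nu)}\|_{\infty,[0,T]}\geq\tfrac c2N^{-1/2}x_j=\tfrac c2\,\ve_N^{1/2}N^{-(\frac12-\frac1q)}.
\]
For large $j$ we have $\frac c2\ve_N^{1/2}\geq\ve_N$, and (ii) follows.\qed

\end{document}
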